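\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\sM}{\mathcal{M}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pg}{\mathbb{P}_g}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fix}{fix}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem*{ques*}{Question}
\newtheorem*{definition*}{Definition}

\begin{document}

\title[First eigenvalues of Galois covers]{Near optimal first eigenvalues for Galois covers of exponential degree}
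\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Weil--Petersson random hyperbolic surface of large genus $g$, and let $G$ be any finite group of order at most $e^{cg}$, where $c=c(\eps)>0$. We prove that a random Galois cover of $X$ with group $G$ has first eigenvalue greater than $\frac14-\eps$, with probability close to one. Abelian groups show that the exponential range is optimal. Consequently every finite group $G$ acts freely on a closed hyperbolic surface with $\lambda_1>\frac14-\eps$ whose quotient has genus $O_\eps(\log 2|G|)$. A similar result holds for deterministic base surfaces with long systole, including principal congruence surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed oriented hyperbolic surface of genus $g$, with first positive Laplace eigenvalue $\lambda_1(X)$ and systole $\sys(X)$. Write $\Pg$ for the Weil--Petersson probability measure on the moduli space $\sM_g$.

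Both extremes of $\lambda_1$ in large genus have been studied closely. At the lower end, Wu--Xue \cite{WX} sharpened a theorem of Schoen--Wolpert--Yau \cite{SWY} to $\lambda_1(X)\geq c\,\mathcal L_1(X)/g^2$, where $\mathcal L_1(X)$ is the least length of a separating multi-geodesic. At the upper end, Huber \cite{Hub} proved $\lambda_1(X)\leq\frac14+o(1)$, and Hide--Magee \cite{HM} showed that $\frac14$ is approached. Following the bound $\frac3{16}-\eps$ of Wu--Xue \cite{WX22} and Lipnowski--Wright \cite{LW}, Anantharaman--Monk \cite{AM} proved that for every $\eps>0$,
\begin{equation}\label{AM}
\lim_{g\to\infty}\Pg\left(\lambda_1(X)\geq\tfrac14-\eps\right)=1.
\end{equation}
Hide--Macera--Thomas \cite{HMT} obtained a polynomial rate. Magee--Puder--van Handel \cite{MPvH} proved the corresponding statement for the new eigenvalues of uniformly random covers of a fixed closed surface.

These constructions do not prescribe any symmetry, and symmetry can obstruct a spectral gap. For example, large cyclic covers of a fixed surface have arbitrarily small first eigenvalue, by Randol \cite{Ran}. We ask how large the genus of the quotient must be for an \emph{arbitrary} finite group to act freely on a surface with $\lambda_1$ close to $\frac14$. For Cayley graphs, Alon--Roichman \cite{AR} showed that $O(\log|G|)$ random generators give a spectral gap. We show that $O(\log |G|)$ handles give the optimal one.

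For a finite group $G$, a \emph{random $G$-cover} of $X$ is the Galois cover $X_\rho$ defined by a uniformly distributed $\rho\in\Hom(\pi_1X,G)$. A disconnected surface has $\lambda_1=0$, so all lower bounds below include connectedness.

\begin{theorem}\label{mt-1}
For every $\eps\in(0,\frac14)$ there is $c>0$ such that, for all large $g$, there is a set $\mathcal U_g\subset\sM_g$ with $\Pg(\mathcal U_g)\geq1-\eps$ and the following property. For every $X\in\mathcal U_g$ and every finite group $G$ with $|G|\leq e^{cg}$, a random $G$-cover satisfies
\[\lambda_1(X_\rho)>\tfrac14-\eps\]
with probability at least $1-e^{-cg}$. The same holds for the cover of degree $d$ defined by a uniformly distributed $\rho\in\Hom(\pi_1X,S_d)$, for every $d\leq e^{cg}$.
\end{theorem}

In particular, if $G_g$ is any sequence of finite groups with $\log|G_g|=o(g)$, then the first eigenvalue of a random $G_g$-cover of a random surface tends to $\frac14$ in probability. The case of the trivial group is \eqref{AM}, which we use as an input.

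\begin{corollary}\label{cor}
For every $\eps\in(0,\frac14)$ there is $C>0$ with the following property. For every finite group $G$ and every $g\geq C\log(2|G|)$, the group $G$ acts freely by orientation preserving isometries on a closed hyperbolic surface with $\lambda_1>\frac14-\eps$, with quotient of genus $g$.
\end{corollary}

Both statements are optimal up to the values of $c$ and $C$. Indeed, Proposition \ref{optimal} shows that $\lambda_1\to0$ along any sequence of abelian covers with $\log|G|/g\to\infty$.

The base surface need not be random.

\begin{theorem}\label{mt-2}
For all $0<\lambda'<\lambda<\frac14$ there are $c,C>0$ such that the following holds for large $g$. Suppose that $X\in\sM_g$ has $\lambda_1(X)\geq\lambda$ and $\sys(X)\geq C\log\log g$, and put $D=\exp(e^{c\sys(X)})$. Then for every finite group $G$ with $|G|\leq D$, a random $G$-cover has $\lambda_1(X_\rho)>\lambda'$ with probability at least $1-1/D$.
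\end{theorem}

For example, principal congruence covers of a compact Shimura curve over $\mathbb Q$ have systole at least $\frac43\log g-O(1)$ by Buser--Sarnak \cite{BSa}. They have $\lambda_1\geq\frac{975}{4096}$ by Kim--Sarnak \cite{Kim} and the Jacquet--Langlands correspondence. So their random $G$-covers keep this bound, up to $\eps$, for all groups of order at most $\exp(g^{c(\eps)})$.

Both theorems follow from a criterion which involves a normalized version of $\mathcal L_1$.

\begin{definition*}
A \emph{domain} in $X$ is a compact connected subsurface $Y$ with non-empty geodesic boundary such that $X\setminus Y$ is connected. Put $r(Y)=|\chi(Y)|$ and, for $m\geq1$,
\[\sI_m(X)=\inf\left\{\frac{\ell(\partial Y)}{r(Y)};\ Y\text{ is a domain with }r(Y)\leq m\right\}.\]
For a finite group $G$ put $\zeta_G(t)=\sum_\tau(\dim\tau)^{-t}$, where $\tau$ runs over the irreducible complex representations of dimension at least $2$.
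\end{definition*}

\begin{theorem}\label{mt-3}
For all $0<\lambda'<\lambda<\frac14$ and $s>0$ there are $K,\eta,c>0$ such that the following holds for large $g$. Let $(\log g)^2\leq m\leq\eta g$, and let $X\in\sM_g$ satisfy
\[\lambda_1(X)\geq\lambda,\qquad\sys(X)\geq s,\qquad\sI_m(X)\geq K.\]
Let $G$ be a finite group with $\zeta_G(g/2)\leq1$ which acts transitively on a set of $d\leq e^{cm}$ points. Then the cover $X_\rho$ of degree $d$ defined by a uniformly distributed $\rho\in\Hom(\pi_1X,G)$ has $\lambda_1(X_\rho)>\lambda'$ with probability at least $1-e^{-cm}$.
\end{theorem}

The closest earlier results that we know concern regular graphs on $n$ vertices. Agarwal--Chandrasekaran--Kolla--Madan \cite{ACKM} proved that random cyclic lifts of exponential order preserve expansion up to a constant factor. Mohanty--O'Donnell--Paredes \cite{MOP} obtained the near Ramanujan bound for $2$-lifts of locally sparse graphs. Jeronimo--Mittal--O'Donnell--Paredes--Tulsiani \cite{JMOPT} extended it to abelian groups of order $\exp(n^{\delta})$, with $\delta$ small, and asked whether it persists beyond that range. Theorem \ref{mt-1} gives the full exponential range for closed surfaces, and for all finite groups.

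We use two ideas from \cite{MOP,JMOPT}. A closed walk which uses some edge exactly once contributes nothing on average, and the other walks can be counted by first encoding their support through a spanning tree. Passing from a geodesic to the subsurface that it fills is taken from \cite{WX22}, and our exceptional geodesics are closely related to the double-filling geodesics of \cite{AM}.

The main new step is Proposition \ref{count}. It counts exceptional geodesics of length proportional to $g$ with the exponent predicted by $\lambda_1(X)$. Such a geodesic lies in a domain which consists mostly of long thin strips. We record the strips that it crosses a bounded number of times, which account for at most half of the length spent in them. The rest of the geodesic lies in a small part of $X$, and there we use the spectral gap of $X$.

\subsection*{One open question}
Hatcher--Petri \cite{HP} constructed surfaces all of whose double covers have new small eigenvalues. They asked whether some double cover always has its new eigenvalues at least $\min\{\lambda_1(X),\frac14\}$. Our results suggest an approximate version for large groups.

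\begin{ques*}
Does Theorem \ref{mt-3} remain true without the hypotheses on $\sys(X)$ and $\sI_m(X)$?
\end{ques*}

\begin{rem*}
Our proof uses both hypotheses. It also gives neither the best constant $c(\eps)$ in Theorem \ref{mt-1} nor the endpoint $\eps=0$.
\end{rem*}

\subsection*{Plan of the paper}
Section \ref{sec-prel} contains the geometric, probabilistic and spectral lemmas. Section \ref{sec-count} proves the counting estimate. In Section \ref{sec-proof} we insert it into the Selberg trace formula and deduce the results above. Section \ref{sec-opti} shows that the exponential range is optimal.

\section{Preliminaries}\label{sec-prel}

Fix $s>0$ and $\lambda\in(0,\frac14)$, and put
\[\sigma=\tfrac12+\sqrt{\tfrac14-\lambda},\qquad\eps_0=\tfrac14\min\{s,1\}.\]
Except in Subsection \ref{sub-I} and Section \ref{sec-opti}, we assume that $\lambda_1(X)\geq\lambda$ and $\sys(X)\geq s$. Constants $C,C_1,C_2,\dots$ depend only on $s$ and $\lambda$, and $C$ may change from line to line. Closed geodesics are oriented when we count them. A closed geodesic is \emph{primitive} if it is not a proper iterate.

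\subsection{Hyperbolic surfaces}
We use two standard facts. A disc or an annulus in a hyperbolic surface has area at most its perimeter \cite[Section 8.1]{Bus}. By Buser's inequality \cite{Bus82}, the Cheeger constant of $X$ is at least some $h_0=h_0(\lambda)>0$.

\begin{lemma}\label{envelope}
There is $C_1\geq1$ with the following property. Suppose that $C_1T\leq g/4$. Let $\gamma$ be a primitive closed geodesic of length at most $T$ which is not simple and non-separating. Then there is a domain $Y$ with
\[\ell(\partial Y)\leq2T,\qquad r(Y)\leq C_1T,\]
such that either $\gamma=\partial Y$ or $\gamma$ lies in the interior of $Y$.
\end{lemma}

\begin{proof}
Take $C_1=\max\{1,(2+h_0^{-1})/\pi\}$. If $\gamma$ is simple and separating, let $Y$ be its side of smaller area. This area is at most $T/h_0$.

Suppose that $\gamma$ is not simple. Add the complementary discs to a thin regular neighborhood of $\gamma$, and straighten the boundary. This gives the open subsurface $F\supset\gamma$ filled by $\gamma$. Its boundary, counted with multiplicity, has length at most $2T$. The components of $F\setminus\gamma$ are discs and annuli, so $\Vol(F)\leq4T$.

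The components of $X\setminus\overline F$ of area at most $\frac12\Vol(X)$ have total area at most $2T/h_0$. Since $4T+2T/h_0\leq2\pi C_1T<\Vol(X)$, there is exactly one other component. Its complement $Y$ is a domain of area at most $2\pi C_1T$, and $\partial Y\subset\partial\overline F$.
\end{proof}

\subsection{Thick-thin decomposition of a domain}
A \emph{strip} in a domain $Y$ is an embedded rectangle $[-w,w]\times[0,a]$ with the metric $du^2+\cosh^2u\,dt^2$, which meets $\partial Y$ exactly in the sides $t=0$ and $t=a$. Its \emph{length} is $2w$. Its \emph{ends} are the arcs $u=\pm w$, and its \emph{waist} is the geodesic arc $u=0$.

\begin{lemma}\label{strips}
Every domain $Y$ contains at most $3r(Y)$ disjoint strips $Z_e$, of lengths $x_e\geq2$, with the following properties.
\begin{enumerate}
\item In each strip, every arc $u=\mathrm{const}$ has length at most $1$.
\item The closure of $Y\setminus\bigcup_eZ_e$ is covered by $Cr(Y)$ balls of radius $2$.
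\item A closed ball of radius $1$ in $X$ meets at most $C_2$ ends.
\end{enumerate}
\end{lemma}

\begin{proof}
The double $DY$ of $Y$ has genus $r(Y)+1$. By the collar theorem \cite[Theorems 4.1.1 and 4.1.6]{Bus}, its primitive closed geodesics of length less than $2\eps_0$ are simple and disjoint, so there are at most $3r(Y)$ of them. Moreover, $\{\inj<\eps_0\}$ is a union of collars about them, with disjoint closures. The collar about a geodesic of length $2a$ has half width $w$ given by $\sinh a\cosh w=\sinh\eps_0$.

Since $2\eps_0<s$, each of these geodesics crosses $\partial Y$. It therefore meets its mirror image, and so equals it. Hence it is the double of an arc orthogonal to $\partial Y$, and its closed collar meets $Y$ in a strip. The ends have length $a\cosh w\in[\eps_0,\sinh\eps_0]$, which gives (1). We keep the strips with $w\geq1$.

The rest of $Y$ is within distance $1$ of the $\eps_0$-thick part of $DY$. That part is covered by $Cr(Y)$ balls of radius $1$, by an area count. Folding $DY$ onto $Y$ gives (2). Finally, the regions $w-1<\pm u<w$ are pairwise disjoint, have area at least $\eps_0/3$, and have diameter at most $3$. This gives (3).
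\end{proof}

Let $\gamma\subset Y$ be a closed geodesic, and consider a maximal subarc of $\gamma$ in $Z_e$. If it joins the two ends, we call it a \emph{traversal}. A traversal has length at least $x_e$ and crosses the waist exactly once. Any other maximal subarc is homotopic, with fixed endpoints, to part of an end. It then has length at most $1$ and misses the waist.

\subsection{Lower bounds for $\sI_m(X)$}\label{sub-I}
In this subsection $C$ is an absolute constant. The first lemma is a variant of Mirzakhani's estimate for the Cheeger constant of a random surface \cite{Mir13}.

\begin{lemma}\label{I-random}
For $K\geq1$ and $1\leq m\leq\frac12e^{-2K}g$ we have $\Pg(\sI_m(X)<K)\leq Ce^{2K}/g$.
\end{lemma}

\begin{proof}
Let $V_{h,b}(x)$ be the Weil--Petersson volume in genus $h$ with boundary lengths $x=(x_1,\dots,x_b)$, and let $V_{h,b}=V_{h,b}(0)$. By \cite[Section 3]{Mir13},
\[V_{h,b}(x)\leq e^{(x_1+\dots+x_b)/2}V_{h,b},\qquad\text{and}\qquad V_{h,b}\leq V_{h+1,b-2}\quad\text{for }b\geq4.\]
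Put $W(r)=(4\pi^2)^r(r-1)!/\sqrt r$. By \cite[Theorem 1.2]{MZ}, the ratio $V_{h,b}/W(2h-2+b)$ is bounded above and below for $b\leq3$. Hence it is bounded above for all $b$.

Domains with $r(Y)=r$ and $b$ boundary curves have a single topological type. Let $h$ and $h'$ be the genera of such a domain and of its complement, and put $N=2g-2$. By Mirzakhani's integration formula \cite{Mir07}, the expected number of them with $\ell(\partial Y)\leq Kr$ is at most
\begin{align*}
\frac C{V_{g,0}}\int_{\sum x_i\leq Kr}V_{h,b}(x)V_{h',b}(x)\prod_ix_i\,dx_i
&\leq Ce^{Kr}\frac{(Kr)^{2b}}{(2b)!}\frac{W(r)W(N-r)}{W(N)}\\
&\leq Ce^{Kr}\frac{(Kr)^{2b}}{(2b)!}\binom Nr^{-1}.
\end{align*}
We sum over $b$ and $r$ and use $\binom Nr\geq(g/r)^r$. This gives
\[\Pg(\sI_m(X)<K)\leq C\sum_{1\leq r\leq m}\Big(\frac{e^{2K}r}g\Big)^r\leq\frac{Ce^{2K}}g\sum_{r\geq1}r2^{1-r}.\qedhere\]
\end{proof}

\begin{lemma}\label{I-systole}
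If $\sys(X)\geq10$, then $\sys(X)\leq C(1+\sI_m(X))\log(m+1)$ for all $m\geq1$.
\end{lemma}

\begin{proof}
Let $Y$ be a domain with $r=r(Y)\leq m$. Take a maximal $1$-separated set of $n$ points in $Y$, for the intrinsic metric. The balls of radius $\frac12$ about them are disjoint. Each contains a disc of radius $\frac14$ or a boundary segment of length $\frac12$. So $n\leq C(r+\ell(\partial Y))$.

Join two of the points by a shortest segment in $Y$ whenever their distance is at most $3$. The resulting abstract graph is connected, and its fundamental group maps onto $\pi_1Y$. Hence a spanning tree and $r+1$ further edges form a subgraph whose rational first homology maps isomorphically onto $H_1(Y;\mathbb Q)$. A graph with $n$ vertices and $n+r$ edges has a cycle with at most $C\frac{n+r}r\log(r+1)$ edges, by Bollob\'as--Szemer\'edi \cite{BSz}. In our subgraph such a cycle is essential in $Y$, and therefore in $X$.
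\end{proof}

\subsection{Random homomorphisms}

\begin{definition}
A primitive closed geodesic is \emph{generic} if it represents a member of a free basis of $\pi_1Y$ for some domain $Y$ with $r(Y)\leq g/4$. All other primitive closed geodesics are \emph{exceptional}.
\end{definition}

For $g\geq4$, a simple non-separating geodesic is generic, since it is a basis element in a one-holed torus.

\begin{lemma}\label{uniform}
Let $g\geq8$ and $\zeta_G(g/2)\leq1$, and let $\rho\in\Hom(\pi_1X,G)$ be uniformly distributed. If $\gamma$ is generic, then the law of $\rho(\gamma)$ has density within $3\cdot2^{-g/2}$ of $1$ with respect to the uniform measure on $G$.
\end{lemma}

\begin{proof}
Let $Y$ be as in the definition. It has $b\leq r(Y)+2$ boundary curves, so the genus $h$ of its complement satisfies
\[2h-2=2g-2-r(Y)-b\geq g.\]
Join the boundary curves by $b-1$ disjoint bands in the complement. We obtain a subsurface $Y'\supset Y$ with one boundary curve, whose complement still has genus $h$. The group $\pi_1Y$ is a free factor of $\pi_1Y'$.

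By Frobenius' formula (see \cite[Section 3]{LS}), the number of extensions of a homomorphism $\rho'\colon\pi_1Y'\to G$ to $\pi_1X$ is
\[|G|^{2h-1}\sum_\tau\frac{\operatorname{tr}\tau(z)}{(\dim\tau)^{2h-1}},\qquad z=\rho'(\partial Y'),\]
where $\tau$ runs over all irreducible representations. Since $z$ is a product of commutators, each one-dimensional $\tau$ contributes $1$. The others contribute at most $\zeta_G(2h-2)\leq2^{-g/2}$ in absolute value. So the restriction of $\rho$ to $\pi_1Y'$ has density within $3\cdot2^{-g/2}$ of $1$ with respect to the uniform measure on $\Hom(\pi_1Y',G)$. Under that measure the image of a basis element is uniform.
\end{proof}

\subsection{Eigenvalues and arcs}
Fix a maximal $1$-separated set $\sN\subset X$. Then $|\sN|\leq Cg$. From now on an \emph{arc} means a geodesic segment, possibly constant or self-intersecting, with both endpoints in $\sN$. The lift of $\sN$ to the hyperbolic plane is $4\eps_0$-separated. Therefore
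\begin{equation}\label{arcs}
\#\{\text{arcs of length}\leq t\text{ starting at a given point}\}\leq Ce^t.
\end{equation}

For each $x\in X$ fix a segment of length at most $1$ from $x$ to a point $\nu(x)\in\sN$. Given a path $\alpha$, extend it by these segments at both endpoints, and let $[\alpha]$ be the arc homotopic to the result. Then $\ell([\alpha])\leq\ell(\alpha)+2$, and $[\alpha\beta]$ is homotopic to $[\alpha][\beta]$. In particular, \eqref{arcs} gives
\begin{equation}\label{all}
\#\{\text{closed geodesics of length}\leq L\}\leq Cge^L.
\end{equation}

The next lemma is a form of the expander mixing lemma.

\begin{lemma}\label{mixing}
Let $S\subset\sN$ and $R\geq1$. For $v,v'\in S$ let $Q(v,v')$ be the number of arcs from $v$ to $v'$ of length at most $R+2$. Then the norm of $Q$ on $\ell^2(S)$ satisfies
\[\|Q\|\leq C\left(e^{\sigma R}+e^R|S|/g\right).\]
\end{lemma}

\begin{proof}
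The matrix $Q$ is symmetric with non-negative entries. So it suffices to bound $\langle Qf,f\rangle$ for $f\geq0$ with $\|f\|=1$. The balls $B(v,\eps_0)$, $v\in S$, are embedded and disjoint. Put $F=\sum_vf(v)\mathbf 1_{B(v,\eps_0)}$. Let $\mathcal B$ be the operator on $L^2(X)$ which integrates the lift of a function over balls of radius $R+3$ in the hyperbolic plane. Then $\langle Qf,f\rangle\leq C\langle\mathcal BF,F\rangle$.

On the Laplace eigenspace with eigenvalue $\mu$, the operator $\mathcal B$ is the scalar $2\pi\int_0^{R+3}\varphi_\mu(t)\sinh t\,dt$, where $\varphi_\mu$ is the spherical function. For $\mu\geq\lambda$ we have $|\varphi_\mu(t)|\leq\varphi_\lambda(t)\leq Ce^{(\sigma-1)t}$, so this scalar is at most $Ce^{\sigma R}$ in absolute value. For $\mu=0$ it is at most $Ce^R$. Finally, $\|F\|^2\leq C$ and $(\int F)^2/\Vol(X)\leq C|S|/g$.
\end{proof}

\section{Uniform bounds for exceptional geodesics}\label{sec-count}

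\begin{proposition}\label{count}
For every $\delta\in(0,1)$ there are $K\geq1$ and $\eta\in(0,\frac14]$, depending only on $\delta,s,\lambda$, such that the following holds for large $g$. Suppose that $(\log g)^2\leq m\leq\eta g$ and $\sI_m(X)\geq K$, and put $T=m/C_1$. Then for every $L\leq T$,
\[\#\{\text{exceptional geodesics of length}\leq L\}\leq e^{\sigma L+4\delta T}.\]
\end{proposition}

The proof attaches a small combinatorial object to each exceptional geodesic. We count these objects first, and then the geodesics attached to each one.

\begin{definition}
An \emph{$n$-skeleton} is a pair $(S,\sA)$, where $\emptyset\neq S\subset\sN$ and $\sA$ is a set of unoriented arcs with endpoints in $S$, such that:
\begin{enumerate}
\item $|S|+|\sA|\leq n$;
\item the arcs of $\sA$, together with the arcs of length at most $3$ between points of $S$, form a connected graph on $S$;
\item each point of $S$ is an endpoint of at most $C_2$ arcs of $\sA$.
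\end{enumerate}
Its \emph{length} is $\sum_{a\in\sA}\ell(a)$. A \emph{passage} is an arc with endpoints in $S$ which is homotopic to $uau'$, where $a\in\sA$ has either orientation and $u,u'$ are arcs of length at most $3$.
\end{definition}

\begin{lemma}\label{skeletons}
For an integer $n\geq1$ and $0\leq\Lambda\leq T+2n$, the number of $n$-skeletons of length at most $\Lambda$ is at most
\[g\,C^n\binom{\lceil T\rceil+6n}{n}e^{\Lambda}.\]
\end{lemma}

\begin{proof}
Choose a rooted spanning tree of the graph in (2). Attach each unused arc of $\sA$ to it by one endpoint, as an extra leaf edge. We obtain a rooted plane tree with $j\leq n$ edges, which are labelled by arcs of total length at most $\Lambda+3n$. Mark each edge as a tree edge in $\sA$, a tree edge outside $\sA$, or an extra edge. These data determine the skeleton.

There are at most $12^j$ marked rooted plane trees with $j$ edges, and at most $Cg$ positions for the root. The integer parts of the edge lengths have sum at most $T+5n$, so they can be chosen in at most $\binom{\lceil T\rceil+6n}n$ ways. Given these, choose the arcs one at a time, moving away from the root. By \eqref{arcs} there are at most $C^je^{\Lambda+3n}$ choices. Summing over $j\leq n$ proves the lemma.
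\end{proof}

\begin{lemma}\label{encode}
Let $K,M,R\geq1$. Suppose that $T=m/C_1\geq1$, $m\leq g/4$ and $\sI_m(X)\geq K$. For a suitable constant $C_3$, put
\[n=\left\lceil C_3T\left(\tfrac1K+\tfrac1M\right)\right\rceil,\qquad N_*=\frac{6MT}K.\]
Then for every exceptional geodesic $\gamma$ of length at most $L\leq T$ there are $L_0\in[0,L]$ and an $n$-skeleton $(S,\sA)$ with the following properties.
\begin{enumerate}
\item The skeleton has length at most $\frac12(L-L_0)+2n$.
\item The curve $\gamma$ is freely homotopic to a closed concatenation of arcs with endpoints in $S$. It consists of at most $N_*$ passages and at most $L_0/R+N_*+1$ arcs of length at most $R+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be the domain given by Lemma \ref{envelope}. Since $r=r(Y)\leq m$, the hypothesis on $\sI_m(X)$ improves this bound to
\begin{equation}\label{r-small}
r\leq\ell(\partial Y)/K\leq2T/K.
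\end{equation}
Let $Z_e$ be the strips of Lemma \ref{strips}, and let $k_e$ be the number of traversals of $Z_e$ by $\gamma$.

We claim that $k_e\neq1$ for all $e$. If $\gamma=\partial Y$, then $k_e=2$. If $\gamma$ is interior and $k_e=1$, then $\gamma$ crosses the waist $\omega$ of $Z_e$ exactly once. Then $\omega$ does not separate $Y$, and $\pi_1Y=\pi_1(Y\setminus\omega)*\langle\gamma\rangle$. So $\gamma$ is generic, a contradiction.

Call $Z_e$ \emph{light} if $2\leq k_e\leq M$, and \emph{heavy} if $k_e>M$. The total number $N$ of traversals of light strips is at most $3rM\leq N_*$. Removing their interiors from the parametrized curve $\gamma$ leaves $N$ closed subarcs, which we call \emph{stretches}. If $N=0$, we cut $\gamma$ at any point and regard it as one stretch. Let $L_0$ be the total length of the stretches, and let $S$ be their image under $\nu$. For each light strip choose a shortest traversal $\alpha_e$, and let $\sA$ be the set of arcs $[\alpha_e]$.

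We check that $(S,\sA)$ is an $n$-skeleton. A point of a stretch lies in a heavy strip, or within distance $1$ of the closure of $Y\setminus\bigcup Z_e$. The heavy strips have total length at most $T/M$. By Lemma \ref{strips}(1) and (2), the stretches are therefore covered by $C(r+T/M)$ balls of radius $3$. So $|S|\leq C(r+T/M)$. Also $|\sA|\leq3r$. With \eqref{r-small} this gives $|S|+|\sA|\leq n$ for a suitable $C_3$.

A strip is a disc. So any traversal $\alpha$ of a light strip $Z_e$ is homotopic to $\beta\alpha_e^{\pm1}\beta'$, where $\beta$ and $\beta'$ run along the ends. The arcs $[\beta]$ and $[\beta']$ have length at most $3$ and endpoints in $S$. Thus $[\alpha]$ is a passage. Moreover, subarcs of a stretch of length at most $1$ give arcs of length at most $3$ between points of $S$. Following $\gamma$, we see that the graph in the definition of a skeleton is connected. The last condition in that definition follows from Lemma \ref{strips}(3).

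Each light strip is traversed at least twice, so $2\sum\ell(\alpha_e)\leq L-L_0$. This proves (1). For (2), cut the stretches into at most $L_0/R+N+1$ pieces of length at most $R$, and apply $[\,\cdot\,]$ to these pieces and to the light traversals.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
We choose the constants in the order $R,\eta,M,K$, and then take $g$ large. Since $T\geq(\log g)^2/C_1$, any factor which is polynomial in $g$ is $e^{o(T)}$.

By Lemma \ref{mixing} we can fix $R$ so that
\begin{equation}\label{Q}
2\|Q\|\leq e^{(\sigma+\delta)R}\qquad\text{whenever }|S|\leq e^{-R}g.
\end{equation}
Put $\eta=\min\{\frac14,e^{-R}\}$. Let $n$ and $N_*$ be as in Lemma \ref{encode}. Choose $M$ so large that, for all $K\geq M$ and large $g$,
\[4n\leq\delta T\qquad\text{and}\qquad g\,C^n\binom{\lceil T\rceil+6n}n\leq e^{\delta T},\]
where $C$ is the constant in Lemma \ref{skeletons}. In particular $n\leq T\leq\eta g$, so \eqref{Q} applies to every $n$-skeleton.

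Fix an integer $j\in[0,L+1]$, and consider the geodesics for which Lemma \ref{encode} gives $\lceil L_0\rceil=j$. By Lemma \ref{skeletons}, the number of skeletons which occur is at most
\begin{equation}\label{first}
\exp\left(\tfrac12(L+1-j)+2n+\delta T\right).
\end{equation}

Fix one of them. Let $P(v,v')$ be the number of passages from $v$ to $v'$. This matrix is symmetric. Its row sums are bounded, by \eqref{arcs} and condition (3) on a skeleton. So $\|P\|\leq C_4$ with $C_4\geq1$. Consider closed concatenations of $N$ passages and $N'$ arcs of length at most $R+2$. There are at most $2^{N+N'}$ ways to order the two kinds of arcs. For each order, the number of concatenations is the trace of the corresponding product of copies of $P$ and $Q$. This trace is at most $n\|P\|^N\|Q\|^{N'}$.

Now sum over $N\leq N_*$ and $N'\leq j/R+N_*+1$, and use \eqref{Q}. A closed geodesic is determined by its free homotopy class. Hence the number of geodesics with this skeleton and this value of $j$ is at most
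\[e^{o(T)}(2C_4)^{N_*}\exp\big((\sigma+\delta)(j+RN_*+R)\big).\]
Choose $K\geq M$ so large that $\frac{6M}K(\log(2C_4)+2R)\leq\frac\delta2$. The last bound is then at most $e^{\sigma j+2\delta T}$ for large $g$.

We multiply by \eqref{first} and sum over $j$. Since $\sigma\geq\frac12$, the total is at most
\[(L+2)\exp\big(\sigma(L+1)+2n+3\delta T\big)\leq e^{\sigma L+4\delta T}.\qedhere\]
\end{proof}

\section{Proofs of Theorems \ref{mt-1}, \ref{mt-2} and \ref{mt-3}}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{mt-3}]
Put $\kappa=\sqrt{\frac14-\lambda}$, $\kappa'=\sqrt{\frac14-\lambda'}$ and $\delta=(\kappa'-\kappa)/9$. Take $K$ and $\eta$ from Proposition \ref{count}. Put $T=m/C_1$ and $c=\delta/C_1$, so that $d\leq e^{\delta T}$.

The spectrum of $X_\rho$ consists of the spectrum of $X$ and the \emph{new} eigenvalues $\frac14+t_j^2$, where $t_j\in[0,\infty)\cup i(0,\frac12]$. For an even function $f\in C_c^\infty(\R)$ put $\hat f(t)=\int f(x)e^{-itx}dx$. Subtract the Selberg trace formula \cite[Theorem 9.5.3]{Bus} for $X$ from the sum of those for the components of $X_\rho$. This gives
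\begin{equation}\label{trace}
\begin{split}
\sum_j\hat f(t_j)={}&(d-1)(g-1)\int_\R\hat f(t)\,t\tanh(\pi t)\,dt\\
&+\sum_\gamma\big(\fix\rho(\gamma)-1\big)\frac{\ell(\gamma_0)f(\ell(\gamma))}{2\sinh(\ell(\gamma)/2)}.
\end{split}
\end{equation}
Here $\gamma$ runs over the closed geodesics of $X$, $\gamma_0$ is the underlying primitive geodesic, and $\fix$ counts fixed points.

Fix an even smooth function $\psi\geq0$ which is positive exactly on $(-\frac12,\frac12)$, and take $f(x)=(\psi*\psi)(x/T)$. Then $f$ is supported in $[-T,T]$, and $\hat f\geq0$ on $\R\cup i\R$. For $y\geq\kappa'$ and large $g$,
\begin{equation}\label{outlier}
\hat f(iy)=T\int(\psi*\psi)(x)\cosh(Tyx)\,dx\geq e^{(\kappa'-\delta)T}.
\end{equation}

We estimate the expectation of the right side of \eqref{trace}. The first term is at most $Cdg$. In the sum over $\gamma$ we have $|\fix\rho(\gamma)-1|\leq d$, and the remaining factor is at most $CTe^{-\ell(\gamma)/2}$. We group the geodesics by the integer part of their length and distinguish three cases.

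\emph{Proper iterates.} By \eqref{all} there are at most $CgLe^{L/2}$ of length at most $L$. They contribute at most $CdgT^3$.

\emph{Generic geodesics.} The action of $G$ is transitive, so $\fix-1$ has mean zero on $G$. Lemma \ref{uniform} gives $|\E(\fix\rho(\gamma)-1)|\leq3d\,2^{-g/2}$. By \eqref{all} and $T\leq g/4$, the expected contribution is at most $CdgT^22^{-g/2}e^{T/2}\leq d$ for large $g$.

\emph{Exceptional geodesics.} By Proposition \ref{count} and $\sigma=\frac12+\kappa$, they contribute at most $CdT^2e^{(\kappa+4\delta)T}$.

Hence $\E\sum_j\hat f(t_j)\leq d\,e^{(\kappa+5\delta)T}\leq e^{(\kappa+6\delta)T}$ for large $g$. All terms on the left are non-negative. By \eqref{outlier} and Markov's inequality, the probability that some new eigenvalue is at most $\lambda'$ is at most
\[e^{(\kappa-\kappa'+7\delta)T}\leq e^{-\delta T}=e^{-cm}.\]
Since $\lambda_1(X)>\lambda'$, the theorem follows.
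\end{proof}

We record when the hypothesis on $\zeta_G$ holds. If $|G|\leq2^{g/2}$, then
\begin{equation}\label{zeta}
\zeta_G(g/2)\leq|G|\,2^{-g/2}\leq1.
\end{equation}
For symmetric groups, $\zeta_{S_d}(1)\to0$ as $d\to\infty$ by Liebeck--Shalev \cite[Theorem 1.1]{LS}. So for large $g$ we have $\zeta_{S_d}(g/2)\leq2^{1-g/2}\zeta_{S_d}(1)\leq1$ for all $d$.

\begin{proof}[Proof of Theorem \ref{mt-1} and Corollary \ref{cor}]
Put $\lambda=\frac14-\frac\eps2$ and $\lambda'=\frac14-\eps$. By \cite[Theorem 4.2]{Mir13}, $\Pg(\sys(X)<s)=O(s^2)$ for small $s$, uniformly in $g$. Fix $s$ so that this probability is at most $\frac\eps2$.

Let $K,\eta,c_0$ be the constants of Theorem \ref{mt-3}, and put $m=\theta g$ with $\theta=\min\{\eta,\frac12e^{-2K}\}$. Let $\mathcal U_g$ be the set of surfaces with $\lambda_1\geq\lambda$, $\sys\geq s$ and $\sI_m\geq K$. By \eqref{AM} and Lemma \ref{I-random}, $\Pg(\mathcal U_g)\geq1-\eps$ for large $g$. Put $c=\min\{c_0\theta,\frac12\log2\}$. Apply Theorem \ref{mt-3} to the action of $G$ on itself, and to the action of $S_d$ on $d$ points. This proves Theorem \ref{mt-1}.

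A connected cover $X_\rho$ defined by the action of $G$ on itself is Galois with deck group $G$. The corollary follows by taking $C$ so large that $g\geq C\log(2|G|)$ forces both $|G|\leq e^{cg}$ and the required lower bound on $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-2}]
Let $K,\eta,c_0$ be the constants of Theorem \ref{mt-3} for $s=1$, and put $m=e^{a\sys(X)}$ with $0<a\leq\frac14$. By Lemma \ref{I-systole} we can fix $a$, depending only on $K$, so that $\sI_m(X)\geq K$ whenever $\sys(X)$ is large. If $\sys(X)\geq\frac2a\log\log g$, then $m\geq(\log g)^2$. The area bound $\sys(X)\leq2\log(4g-2)$ gives $m\leq2\sqrt g\leq\eta g$ for large $g$.

Take $c=a/2$ and $C=2/a$. Then $D=e^{\sqrt m}\leq\min\{e^{c_0m},2^{g/2}\}$ for large $g$. The conclusion follows from \eqref{zeta} and Theorem \ref{mt-3}.
\end{proof}

\section{Optimality of the exponential range}\label{sec-opti}

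The following pigeonhole argument is the analogue of the obstruction for graphs in \cite{ACKM}, and a uniform version of Randol's examples \cite{Ran}. We include it because it needs no assumption on the base surface. In this section $C$ is an absolute constant.

\begin{proposition}\label{optimal}
For every $\mu>0$ there is $B>0$ with the following property. If $X'\to X$ is a connected Galois cover of any $X\in\sM_g$, with abelian group $G$ of order greater than $e^{Bg}$, then $\lambda_1(X')<\mu$.
\end{proposition}

\begin{proof}
Let $t>0$ be small, and write $X_t=\{\inj\geq t\}$. Take a maximal $t/4$-separated subset of $X_t$, and let $U_i$ be the open balls of radius $t/2$ about its points. They are embedded and have bounded overlap, and their pairwise intersections are connected. At most $Cg/t^2$ pairs of them meet. Choose a partition of unity $\{\psi_i\}$ on $X_t$, subordinate to $\{U_i\}$, with $|\nabla\psi_i|\leq C/t$.

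Choose a lift $U_i'\subset X'$ of each $U_i$, and let $a_{ij}\in G$ be the transition elements. The group $G$ has $|G|$ characters. Suppose that
\[|G|>\lceil2\pi/t^2\rceil^{Cg/t^2}.\]
Then two different characters differ by at most $t^2$ at every $a_{ij}$. Their quotient is a character $\xi\neq1$ with $|\xi(a_{ij})-1|\leq t^2$ for all $i,j$.

Let $u_i$ be the function on the preimage of $U_i$ which equals $\xi(a)$ on $aU_i'$. Over $X_t$ put $u=\sum_i\psi_iu_i$. Since $|u_i-u_j|\leq t^2$ on overlaps, we have $1-t^2\leq|u|\leq1$ and $|\nabla u|\leq Ct$.

By the collar theorem, $X\setminus X_{2t}$ has area at most $Ctg$, and $\log\sinh\inj$ is $1$-Lipschitz there. So there is a function $0\leq\phi\leq1$ on $X$ with $|\nabla\phi|\leq C$ which equals $1$ on $X_{2t}$ and vanishes outside $X_t$. The function $\phi u$ on $X'$ transforms by $\xi$, so it has mean zero. Its Rayleigh quotient is at most $Ct$. It remains to choose $t$ with $Ct<\mu$.
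\end{proof}

Thus $e^{cg}$ in Theorem \ref{mt-1} cannot be replaced by any superexponential function of $g$, and $C\log(2|G|)$ in Corollary \ref{cor} cannot be replaced by $o(\log|G|)$. This remains so if $\frac14-\eps$ is replaced by any positive constant.

\end{document}
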